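# Gaussian Phase Transitions without Rotation Invariance: a Min-Max Theorem for Arbitrary Covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** The precise theory of convex programs with Gaussian data rests on the conic kinematic formula and on Gordon's comparison inequality. Both tools require a covariance of a special form. We develop a theory that assumes no such form. For an arbitrary Gaussian matrix, we show that the value of a convex-concave min-max problem is approximated, with an explicit error, by the value of a deterministic game between two probability measures. Under strong convexity we also approximate the law of the saddle point. The error is small as soon as the covariance operator is small compared with the matrix, and we show that this condition is sharp in order. We then locate the phase transition of exact recovery, in the proportional regime, for every convex cone and every Gaussian matrix whose covariance is bounded and non-degenerate in a weak sense. The transition occurs at a generalised statistical dimension given by an explicit formula. Our approach combines: (1) Gaussian interpolation, (2) the Poincaré inequality, (3) fixed-point couplings, and (4) a perturbation argument that turns approximate statements into exact ones.

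## 1 Introduction

### 1.1 Overview

Let $C\subset\mathbb R^n$ be a closed convex cone and let $X$ be a random $m\times n$ matrix. The success of many convex recovery procedures is equivalent to the event $C\cap\ker X=\{0\}$. When $X$ has independent standard Gaussian entries, the probability of this event is very well understood. Amelunxen, Lotz, McCoy and Tropp [3] proved that it passes from zero to one as $m$ crosses the *statistical dimension* $\delta_C$. Goldstein, Nourdin and Peccati [11] showed that, under a variance condition, the passage has a Gaussian profile. Kabluchko [14] recently found the necessary and sufficient condition for the underlying central limit theorem. In parallel, the inequality of Gordon [12], in the two-sided form of Stojnic [19] and of Thrampoulidis, Oymak and Hassibi [20], describes the value and the optimiser of general convex programs driven by $X$.

These results use the rotation invariance of $X$, and much later work aims to weaken this assumption. Oymak and Tropp [17] allow independent non-Gaussian entries of equal variance. The Gaussian min-max theorem has been extended to independent blocks of rows with different covariances [2], to sums of Kronecker products of positive semidefinite matrices [16], and to repeated features [8]. Variance profiles are studied by message passing in [5]. In each case the covariance has a prescribed algebraic form.

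For *spectral* questions no such form is needed. Bandeira, Boedihardjo and van Handel [4] showed that the spectrum of an essentially arbitrary Gaussian matrix is governed by a deterministic model, which can be computed from the matrix Dyson equation (see also [1]). Our principal aim is to establish the counterpart of this fact for convex optimisation, and to deduce from it the location of conic phase transitions. To our knowledge, neither was known for a general covariance.

### 1.2 Elements of Gaussian matrices and conic geometry

Throughout, $X$ is a centred Gaussian $m\times n$ matrix with arbitrary covariance, and $d=m+n$. We write $z=(x,y)\in\mathbb R^n\times\mathbb R^m$, and split $d\times d$ matrices into blocks accordingly. Matrices carry the inner product $\langle B,B'\rangle=\operatorname{tr}(B^TB')$, the associated norm $\|\cdot\|_{HS}$, and the operator norm $\|\cdot\|$. The Euclidean unit ball is denoted by $\mathbb B$.

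*Covariance maps.* Set
$$
\Sigma(B)=E[XBX^T],\quad \Gamma(B)=E[X^TBX],\quad H=\begin{pmatrix}0&X^T\\X&0\end{pmatrix},\quad \mathcal S(B)=E[HBH].
$$
The maps $\Sigma$ and $\Gamma$ are adjoint to each other, $\mathcal S$ is self-adjoint, and
$$
\mathcal S(B)_{xx}=\Gamma(B_{yy}),\qquad \mathcal S(B)_{yy}=\Sigma(B_{xx}).\tag{1.1}
$$
We write $H=\sum_k g_kA_k$, with deterministic symmetric $A_k$ and independent standard Gaussian $g_k$. Thus $\mathcal S(B)=\sum_kA_kBA_k$.

*Parameters.* Fix non-empty compact convex sets $\mathcal X\subset\mathbb R^n$ and $\mathcal Y\subset\mathbb R^m$, and let $\mathcal Z=\mathcal X\times\mathcal Y$. Define
$$
\sigma^2=\|EH^2\|,\quad v^2=\sup_{\|B\|_{HS}\le1}\operatorname{Var}\langle B,X\rangle,\quad r=\max_{z\in\mathcal Z}\|z\|,\quad w^2=\max_{z\in\mathcal Z}\|\mathcal S(zz^T)\|.
$$
The first two parameters are those of [4]. For $u=(u_x,u_y)$ one has $\langle u,Hz\rangle=\langle X,u_yx^T+yu_x^T\rangle$, so that $w\le vr$. Our errors will be expressed through
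$$
\Delta=\sqrt{2d}\,\sigma vwr\ \le\ \sqrt{2d}\,\sigma v^2r^2 .
$$

*Saddle points.* A continuous function $\psi:\mathcal Z\to\mathbb R$ is *$\kappa$-convex-concave*, for $\kappa>0$, if $\psi-\frac\kappa2(\|x\|^2-\|y\|^2)$ is convex in $x$ and concave in $y$. Let $\mathcal M$ be the cone of symmetric $d\times d$ matrices $M$ with $M_{xx}\succeq0\succeq M_{yy}$. For $M\in\mathcal M$ and $u\in\mathbb R^d$, put
$$
\Phi(M,u)=\min_{x\in\mathcal X}\max_{y\in\mathcal Y}\Big\{\psi(z)+\tfrac12\langle z,Mz\rangle+\langle u,z\rangle\Big\},
$$
and let $z(M,u)$ be the unique saddle point. By (1.1), $\mathcal S$ maps $-\mathcal M$ into $\mathcal M$.

*The Gaussian width of a measure.* All probability measures below have a finite second moment, and we write $Q_\mu=\int xx^Td\mu(x)$. For $\Sigma\succeq0$, let
$$
\mathcal W(\Sigma,\mu)=\max E\langle\xi,x\rangle,
$$
where the maximum runs over all couplings of $\xi\sim\mathcal N(0,\Sigma)$ and $x\sim\mu$. This functional goes back to Fernique [10]. Recall that $\delta_C=E\|\Pi_C(g)\|^2$, where $\Pi_C$ is the metric projection and $g$ is standard Gaussian. Recall also that $\|\Pi_C(u)\|=\max_{x\in C\cap\mathbb B}\langle u,x\rangle$.

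We use three elementary properties. The first follows by writing a Gaussian vector as a sum of independent ones, and the other two follow from the Cauchy-Schwarz inequality.

- **(W1)** $\mathcal W$ is non-decreasing and subadditive in $\Sigma$, and $\mathcal W(t^2\Sigma,\mu)=t\,\mathcal W(\Sigma,\mu)$ for $t\ge0$.
- **(W2)** $\mathcal W(\Sigma,\mu)^2\le\operatorname{tr}(\Sigma B)\operatorname{tr}(Q_\mu B^{-1})$ for every $B\succ0$.
- **(W3)** If $\mu$ is carried by $C$, then $\mathcal W(I,\mu)^2\le\delta_C\operatorname{tr}Q_\mu$. Equality holds when $\mu$ is the law of $\Pi_C(g)$.

### 1.3 Main theoretical contributions

We study the random variable
$$
V=V(\psi)=\min_{x\in\mathcal X}\max_{y\in\mathcal Y}\{\langle y,Xx\rangle+\psi(x,y)\}=\Phi(H,0)
$$
and the saddle point $z_X=z(H,0)$. A non-zero mean of $X$ can be absorbed into $\psi$. We shall replace the random matrix by a random vector and a deterministic matrix.

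**Definition 1.1.** Let $Q\succeq0$ and $R\in-\mathcal M$. Let $\zeta_*\sim\mathcal N(0,\mathcal S(Q))$ and $z_*=z(\mathcal S(R),\zeta_*)$. The pair $(Q,R)$ *solves the Dyson system* if
$$
E[z_*z_*^T]=Q,\qquad E[z_*\zeta_*^T]=R\,\mathcal S(Q).\tag{1.2}
$$
The *value* of the solution is $V_*=E[\psi(z_*)+\langle\zeta_*,z_*\rangle]$.

For a quadratic $\psi$ without constraints, the second equation is satisfied by solutions of the matrix Dyson equation $R=-(\nabla^2\psi+\mathcal S(R))^{-1}$. This explains the name.

**Theorem 1.1.** *Let $X$ be any centred Gaussian matrix and let $\psi$ be $\kappa$-convex-concave. Then the following holds.*

1. *The Dyson system has a solution. If $\psi(x,y)=\phi(x)-\chi(y)$, it has a solution with $R$ block-diagonal.*
2. *For every solution, $|EV-V_*|\le\Delta/\kappa^2$.*
3. *For every solution and every 1-Lipschitz $f:\mathbb R^d\to\mathbb R$,*
$$
|Ef(z_X)-Ef(z_*)|\le10\sqrt{\Delta/\kappa^3}.
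$$

For separated objectives there is a closed formula, which needs no strong convexity.

**Theorem 1.2.** *Let $X$ be any centred Gaussian matrix. Let $\psi(x,y)=\phi(x)-\chi(y)$, with $\phi$ and $\chi$ continuous and convex. For probability measures $\mu$ on $\mathcal X$ and $\nu$ on $\mathcal Y$, set*
$$
\mathcal F(\mu,\nu)=\mathcal W(\Sigma(Q_\mu),\nu)-\mathcal W(\Gamma(Q_\nu),\mu)+\int\phi\,d\mu-\int\chi\,d\nu .
$$
*Then $\inf_\mu\sup_\nu\mathcal F=\sup_\nu\inf_\mu\mathcal F$. This common value $\mathcal V$ satisfies*
$$
|EV-\mathcal V|\ \le\ 2(\Delta r^4)^{1/3}\ \le\ 2\sigma r^2\Big(\frac{\sqrt{2d}\,v^2}{\sigma^2}\Big)^{1/3}.\tag{1.3}
$$

For standard Gaussian entries one has $\Sigma(Q)=\operatorname{tr}(Q)I$ and $\Gamma(Q)=\operatorname{tr}(Q)I$, and $\mathcal F$ is an averaged form of Gordon's auxiliary objective. In both theorems the expectation describes $V$ itself, since Gaussian concentration gives $P(|V-EV|>t)\le2\exp(-2t^2/(v^2r^4))$.

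**Remark 1.1.**

(a) The natural size of the random term in $V$ is $\sigma r^2$. Hence (1.3) is informative, for all convex sets, when $v\ll d^{-1/4}\sigma$. For independent standard entries, $v/\sigma$ is of order $d^{-1/2}$, so there is room for strong dependence.

(b) The exponent $1/4$ cannot be improved. In Section 5.2 we give an example with $v\asymp d^{-1/4}\sigma$ in which $|EV-\mathcal V|$ is of order $\sigma r^2$. This contrasts with the spectral theory of [4], where $v/\sigma$ only needs to be polylogarithmically small.

(c) The parameter $w$ gives more for delocalised sets. If the entries of $X$ are independent, then $w\le\sqrt2\,\sigma\max_{\mathcal Z}\|z\|_\infty$. When this maximum is $O(r/\sqrt d)$, the relative error in (1.3) is $O((v/\sigma)^{1/3})$.

(d) The value $\mathcal V$ depends on $X$ only through the variances $\operatorname{Var}\langle y,Xx\rangle$, although these do not determine the law of $X$.

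**Remark 1.2.** Our proof uses an interpolation whose path is chosen by a differential equation. This device is due to Barbier and Macris [6], in the setting of Bayesian inference. The estimate of its remainder and the couplings of Section 3 are what allow us to treat a general covariance.

### 1.4 Applications to exact recovery of structured unknowns

Let $L\ge1$. We call $X$ *$L$-flat* if
$$
\operatorname{Var}\langle y,Xx\rangle\ge\|x\|^2\|y\|^2\ \text{ for all }x,y,\qquad\text{and}\qquad v^2\le L .
$$
This is a variant of the flatness condition of [1]. For $Q\succeq0$, it implies
$$
\operatorname{tr}(Q)I\preceq\Sigma(Q)\preceq L\operatorname{tr}(Q)I,\quad\text{and the same bounds for }\Gamma(Q).\tag{1.4}
$$
Every $X$ whose $mn\times mn$ covariance matrix has its spectrum in $[1,L]$ is $L$-flat. Examples include variance profiles and stationary Gaussian arrays with a spectral density between $1$ and $L$. Singular covariances are allowed as well.

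For $m\times m$ matrices $Q\succeq0$ and $B\succ0$, let $\zeta\sim\mathcal N(0,\Gamma(Q))$ and put
$$
\delta(C;Q,B)=E\sup_{x\in C}\{2\langle\zeta,x\rangle-\langle x,\Gamma(B)x\rangle\}.
$$
We define the *statistical dimension of $C$ relative to $X$* by
$$
\delta_X(C)=m\,\inf_{Q\succeq0,\ Q\neq0}\ \sup_{B\succ0}\ \frac{\delta(C;Q,B)}{\operatorname{tr}(QB^{-1})}.\tag{1.5}
$$

**Theorem 1.3 (Phase transition).** *For every $L\geq 1$ there are constants $c_0,c>0$ with the following property. Let $X$ be $L$-flat with $d\le Lm$, let $C\subset\mathbb R^n$ be a closed convex cone, and let $c_0m^{-1/48}\le\varepsilon\le1$. Then, with probability at least $1-4\exp(-c\varepsilon^{16}m)$:*

1. *if $\delta_X(C)\le(1-\varepsilon)m$, then $\|Xx\|\ge c\varepsilon^8\sqrt m\,\|x\|$ for all $x\in C$;*
2. *if $\delta_X(C)\ge(1+\varepsilon)m$, then $XC=\mathbb R^m$.*

To apply this, let $f$ be a proper convex function, and let $C$ be the closure of its descent cone $\mathcal D$ at $x_0$. Assume that $C$ is not a subspace. The vector $x_0$ is the unique minimiser of $f$ on $\{x:Xx=Xx_0\}$ if and only if $\mathcal D\cap\ker X=\{0\}$ (see [3]).

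In case 1, recovery therefore succeeds. In case 2, $X$ maps the relative interior of $C$ onto $\mathbb R^m$ [18, Theorem 6.6]. This relative interior lies in $\mathcal D\setminus\{0\}$, so recovery fails. Thus *the transition takes place at $\delta_X(C)=m$*.

**Remark 1.3.**

(a) Suppose that $Xx$ is a standard Gaussian vector for every unit vector $x$. Then $\Gamma(B)=\operatorname{tr}(B)I$, and $\delta(C;Q,B)=\delta_C\operatorname{tr}Q/\operatorname{tr}B$. Moreover,
$$
\inf_B\operatorname{tr}(B)\operatorname{tr}(QB^{-1})=(\operatorname{tr}Q^{1/2})^2\le m\operatorname{tr}Q,
$$
with equality for $Q=I$. Hence $\delta_X(C)=\delta_C$, and the threshold of [3] holds for every cone, whatever the remaining correlations. One example is a complex Gaussian matrix written in real coordinates, which is $2$-flat.

(b) Letting $B\downarrow Q$ in (1.5) gives $\delta_X(C)\ge\inf_Q\delta_{\Gamma(Q)^{1/2}C}$. So the threshold of a flat matrix is never below that of the best matrix with i.i.d. $\mathcal N(0,\Gamma(Q))$ rows. For independent entries $\Gamma(Q)$ is diagonal, so no flat variance profile does better than the best rescaling of the columns.

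(c) Theorem 1.3 locates the transition, but does not describe its shape. We do not prove an analogue of the Gaussian profile of [11], and we make no claim that the exponents $1/48$, $8$ and $16$ are optimal.

### 1.5 Connections with constrained statistical inference

Suppose that $\hat x$ minimises $\ell(Xx)+\phi(x)$ over $\mathcal X$, where $\ell(u)=\max_{y\in\mathcal Y}\{\langle y,u\rangle-\chi(y)\}$ is a loss function. Suppose also that $\phi$ and $\chi$ are continuous and $\kappa$-strongly convex. Take a block-diagonal solution in Theorem 1.1. The law of $\hat x$ is then within Wasserstein distance $10\sqrt{\Delta/\kappa^3}$ of the law of
$$
\operatorname*{argmin}_{x\in\mathcal X}\Big\{\phi(x)+\tfrac12\langle x,\Gamma(R_{yy})x\rangle+\langle\zeta,x\rangle\Big\},\qquad\zeta\sim\mathcal N(0,\Gamma(Q_{yy})).
$$
This is a penalised least squares estimator in a Gaussian sequence model. Neither the observations nor the features need to be independent, and neither the loss nor the penalty needs to be a sum over coordinates.

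### 1.6 Plan

Section 2 contains the interpolation estimate. Theorems 1.1 and 1.2 are proved in Section 3. In Section 4 we prove a statement for two cones and deduce Theorem 1.3. The Appendix in Section 5 states the standard tools (T1)–(T5) that we use, and gives the example announced in Remark 1.1.

## 2 Gaussian saddle points: regularity and interpolation

In this section $\psi$ is $\kappa$-convex-concave. We use the compact convex sets
$$
\mathcal Q=\operatorname{conv}\{zz^T:z\in\mathcal Z\},\qquad\mathcal R=\{R\in-\mathcal M:\|R\|\le1/\kappa\}.
$$
Note that $\|\mathcal S(Q)\|\le w^2$ for every $Q\in\mathcal Q$. The first lemma is standard, and we include its proof for completeness. Increments of $M$ are taken within $\mathcal M$.

**Lemma 2.1.**

(a) *One has $\|z(M,u)-z(M',u')\|\le\kappa^{-1}(\|u-u'\|+r\|M-M'\|)$.*

(b) *The function $\Phi$ is differentiable, with $d\Phi=\frac12\langle z,dM\,z\rangle+\langle du,z\rangle$.*

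(c) *For every $M$ and almost every $u$, the derivative $R(M,u)=\partial z/\partial u$ exists and belongs to $\mathcal R$. At such a point, $z$ is differentiable in $(M,u)$, with $dz=R\,(du+dM\,z)$.*

*Proof.* Write $z=z(M,u)$ and $z'=z(M',u')$, and let $F$ and $F'$ be the corresponding objectives. By the first-order optimality conditions, $z$ is characterised by the relation
$$
z=z(0,Mz+u).\tag{2.1}
$$
Consequently,
$$
z'=z\big(M,\ u'+(M'-M)z'\big).\tag{2.2}
$$
Strong convexity shows that $F(x',y)-F(x,y')$ and $F'(x,y')-F'(x',y)$ are both at least $\frac\kappa2\|z-z'\|^2$. When $M=M'$, adding these inequalities gives $\kappa\|z-z'\|\le\|u-u'\|$. Together with (2.2), this proves (a).

Part (b) follows from (a) and from the bounds
$$
(F'-F)(x',y)\le\Phi(M',u')-\Phi(M,u)\le(F'-F)(x,y').
$$

By Rademacher's theorem, $R$ exists almost everywhere and $\|R\|\le1/\kappa$. By (b), $R$ is the Hessian of $\Phi(M,\cdot)$. This function is concave in $u_x$ and convex in $u_y$, so $R\in-\mathcal M$. The last claim follows from (2.2). ∎

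In particular, let $u$ be a centred Gaussian vector with invertible covariance. Integration by parts gives
$$
E\,R(M,u)=E[z(M,u)u^T]\operatorname{Cov}(u)^{-1}.\tag{2.3}
$$
By Lemma 2.1(a), this matrix is Lipschitz in $M$ and continuous in $\operatorname{Cov}(u)$.

The next statement holds for *every* $Q$. We shall use this freedom in Section 3.

**Proposition 2.1.** *For every $\eta>0$ there is a continuous map $\Lambda:\mathcal Q\to\mathcal M$ such that, for all $Q\in\mathcal Q$ and $\zeta\sim\mathcal N(0,\mathcal S(Q))$,*
$$
\Big|EV-E\Phi(\Lambda(Q),\zeta)+\tfrac12\langle Q,\Lambda(Q)\rangle\Big|\le\frac{\Delta}{\kappa^2}+\eta .
$$

*Proof.* We divide the proof into three steps.

*Step 1: the path.* Fix $\epsilon>0$. Let $H$, $\zeta$ and $g\sim\mathcal N(0,I_d)$ be independent, and put $u_t=\sqrt{1-t}\,\zeta+\epsilon g$. Consider the equation
$$
\Lambda_t=\int_t^1\mathcal S\Big(E\,R(\sqrt sH+\Lambda_s,u_s)\Big)ds,\qquad 0\le t\le1 .
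$$
The integrand takes its values in $\mathcal M$. By (2.3), it is continuous in $(s,\Lambda_s,Q)$ and uniformly Lipschitz in $\Lambda_s$. Picard iteration therefore gives a unique solution in $\mathcal M$, which depends continuously on $Q$. We set $\Lambda(Q)=\Lambda_0$ and
$$
F(t)=E\,\Phi(\sqrt tH+\Lambda_t,u_t).
$$
Then $F(1)$ and $F(0)$ differ from $EV$ and $E\Phi(\Lambda_0,\zeta)$, respectively, by at most $\epsilon r\sqrt d$.

*Step 2: the derivative.* Fix $t\in(0,1)$, and write $z$ and $R$ for the saddle point and its derivative at $(\sqrt tH+\Lambda_t,u_t)$. By Lemma 2.1(b),
$$
F'(t)=\frac{E\langle z,Hz\rangle}{4\sqrt t}+\frac12\langle\dot\Lambda_t,Ezz^T\rangle-\frac{E\langle\zeta,z\rangle}{2\sqrt{1-t}} .
$$
By Lemma 2.1(c), $\partial z/\partial g_k=\sqrt t\,RA_kz$. Integration by parts gives
$$
E\langle z,Hz\rangle=2\sqrt t\,E\langle\mathcal S(zz^T),R\rangle,\qquad E\langle\zeta,z\rangle=\sqrt{1-t}\,\langle\mathcal S(Q),ER\rangle .
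$$
Since $\dot\Lambda_t=-\mathcal S(ER)$ and $\mathcal S$ is self-adjoint, we obtain
$$
F'(t)-\tfrac12\langle Q,\dot\Lambda_t\rangle=\tfrac12E\big\langle\mathcal S(zz^T)-E\mathcal S(zz^T),\,R\big\rangle .\tag{2.4}
$$

*Step 3: the remainder.* Let $J$ be the Jacobian of $z$ with respect to all the standard Gaussian variables that generate $H$, $\zeta$ and $g$. Then
$$
JJ^T=R\big(t\mathcal S(zz^T)+(1-t)\mathcal S(Q)+\epsilon^2I\big)R\preceq\kappa^{-2}(w^2+\epsilon^2)I .
$$
Let $(B_\alpha)$ be an orthonormal basis of the symmetric matrices. We apply the Poincaré inequality (T1) to each of the variables $\langle B_\alpha,\mathcal S(zz^T)\rangle=\langle z,\mathcal S(B_\alpha)z\rangle$. This gives
$$
E\|\mathcal S(zz^T)-E\mathcal S(zz^T)\|_{HS}^2\le\frac{4(w^2+\epsilon^2)}{\kappa^2}\,E\sum_\alpha\|\mathcal S(B_\alpha)z\|^2 .
$$
The last sum can only increase if we use an orthonormal basis of all $d\times d$ matrices. For the basis $(e_ie_j^T)$,
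$$
\sum_{i,j}\|\mathcal S(e_ie_j^T)z\|^2=\sum_{k,l}\langle A_k,A_l\rangle\langle A_kz,A_lz\rangle\le2v^2\sum_k\|A_kz\|^2\le2v^2\sigma^2r^2 .
$$
Here we used that the Gram matrix $(\langle A_k,A_l\rangle)_{k,l}$ has operator norm $2v^2$.

Since $\|R\|_{HS}\le\sqrt d/\kappa$, the right-hand side of (2.4) is bounded in absolute value by
$$
\kappa^{-2}\sqrt{2d}\,\sigma vr\sqrt{w^2+\epsilon^2}.
$$
To conclude, integrate (2.4) over $[0,1]$ and take $\epsilon$ small. ∎

## 3 Closing the loop: the Dyson system and the min-max formulae

### 3.1 Existence of solutions

*Proof of Theorem 1.1, Part 1.* Fix $\epsilon>0$. For $(Q,R)\in\mathcal Q\times\mathcal R$, let $u\sim\mathcal N(0,\mathcal S(Q)+\epsilon^2I)$ and $z=z(\mathcal S(R),u)$. By (2.3) and Lemma 2.1, the map
$$
(Q,R)\mapsto\big(Ezz^T,\ E[zu^T]\operatorname{Cov}(u)^{-1}\big)
$$
is continuous from $\mathcal Q\times\mathcal R$ to itself. Brouwer's theorem gives a fixed point. Any limit of these fixed points as $\epsilon\to0$ solves (1.2).

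Now let $\psi=\phi-\chi$. If $R$ is block-diagonal, then so is $\mathcal S(R)$. The problems in $x$ and $y$ then separate, and $\partial z/\partial u$ is block-diagonal. So the same argument applies within the block-diagonal matrices. ∎

### 3.2 A saddle inequality

Fix a solution $(Q_*,R_*)$, with its associated $\zeta_*$, $z_*=(x_*,y_*)$ and $V_*$. The following lemma shows that the minimising player cannot gain by deviating from $x_*$, provided that the Gaussian field changes accordingly.

**Lemma 3.1.** *Let $x$ be any random element of $\mathcal X$, defined on the same space as $\zeta_*$, and let $\hat z=(x,y_*)$. Suppose that $(\zeta,\zeta_*)$ is centred Gaussian, with*
$$
E\zeta\zeta^T=\mathcal S(E\hat z\hat z^T),\qquad E\zeta\zeta_*^T=\mathcal S(E\hat zz_*^T).\tag{3.1}
$$
*Then $\zeta-\zeta_*$ has no $x$-component, almost surely, and*
$$
E[\psi(\hat z)+\langle\zeta,\hat z\rangle]\ge V_*+\frac\kappa2E\|\hat z-z_*\|^2 .
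$$

*Proof.* Put $e=\hat z-z_*=(x-x_*,0)$. The covariance of $\zeta-\zeta_*$ is $\mathcal S(Eee^T)$, whose $xx$ block vanishes by (1.1). This proves the first claim, and shows that $\langle\zeta-\zeta_*,\hat z\rangle=\langle\zeta-\zeta_*,z_*\rangle$.

By Gaussian regression, $E[\zeta-\zeta_*\mid\zeta_*]=\Theta\zeta_*$ for a matrix $\Theta$ with $\Theta\,\mathcal S(Q_*)=\mathcal S(Eez_*^T)$. Since $z_*$ is a function of $\zeta_*$, the second equation of (1.2) gives
$$
E\langle\zeta-\zeta_*,z_*\rangle=\operatorname{tr}\big(\Theta\,\mathcal S(Q_*)R_*\big)=\operatorname{tr}\big(\mathcal S(Eez_*^T)R_*\big)=E\langle e,\mathcal S(R_*)z_*\rangle .
$$
Therefore,
$$
E[\psi(\hat z)+\langle\zeta,\hat z\rangle]-V_*=E\big[\psi(\hat z)-\psi(z_*)+\langle\zeta_*+\mathcal S(R_*)z_*,\,e\rangle\big].
$$
By (2.1), $x_*$ minimises the $\kappa$-strongly convex function
$$
x\mapsto\psi(x,y_*)+\langle\zeta_*+\mathcal S(R_*)z_*,(x,y_*)\rangle .
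$$
So the expression under the last expectation is at least $\frac\kappa2\|e\|^2$. ∎

The setting is symmetric in the two players. Indeed, exchange $x$ and $y$, and replace $(X,\psi,\zeta_*,R_*)$ by $(-X^T,-\psi,-\zeta_*,-R_*)$. This preserves (1.2) and $\Delta$, and changes the signs of $V$ and $V_*$. Every lower bound below therefore has a matching upper bound.

### 3.3 Proof of Theorem 1.1

**Proposition 3.1.** *Let $f$ be $\ell$-Lipschitz on $\mathcal Z$, and suppose that $\psi+f$ is $\kappa'$-convex-concave. Then*
$$
|EV(\psi+f)-V_*-Ef(z_*)|\le\frac{\ell^2}{2\kappa}+\frac{\Delta}{\kappa'^2}.
$$

*Proof.* By symmetry, it suffices to bound $EV(\psi+f)$ from below. Let $\Phi^f$ and $z^f$ be the value and saddle point maps of $\psi+f$. Let $\Lambda$ be the map given by Proposition 2.1 for $\psi+f$ and some $\eta>0$.

Let $\mathcal B$ be the set of pairs $(Q,B)$ such that $Q\in\mathcal Q$ and
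$$
\begin{pmatrix}Q&B\\B^T&Q_*\end{pmatrix}\succeq0 .
$$
This set is non-empty, compact and convex. Since $\mathcal S(B)=\sum_kA_kBA_k$, applying $\mathcal S$ to each block preserves positive semidefiniteness. Hence, for $(Q,B)\in\mathcal B$, there is a centred Gaussian pair $(\zeta,\zeta_*)$ with $E\zeta\zeta^T=\mathcal S(Q)$ and $E\zeta\zeta_*^T=\mathcal S(B)$.

Let $x$ be the first component of $z^f(\Lambda(Q),\zeta)$, and let $\hat z=(x,y_*)$. The map
$$
(Q,B)\mapsto(E\hat z\hat z^T,\ E\hat zz_*^T)
$$
is continuous from $\mathcal B$ to itself. Choose a fixed point, by Brouwer's theorem. Then (3.1) holds.

Since $x$ is optimal for the minimising player and $y_*\in\mathcal Y$,
$$
\Phi^f(\Lambda(Q),\zeta)\ge\psi(\hat z)+f(\hat z)+\tfrac12\langle\hat z,\Lambda(Q)\hat z\rangle+\langle\zeta,\hat z\rangle .
$$
At the fixed point, the quadratic term has expectation $\frac12\langle Q,\Lambda(Q)\rangle$. It therefore cancels the correction term in Proposition 2.1, whatever the matrix $\Lambda(Q)$ may be. Using Lemma 3.1, we get
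$$
\begin{aligned}
EV(\psi+f)+\frac\Delta{\kappa'^2}+\eta&\ge E[\psi(\hat z)+\langle\zeta,\hat z\rangle+f(\hat z)]\\
&\ge V_*+Ef(z_*)+E\Big[\frac\kappa2\|\hat z-z_*\|^2-\ell\|\hat z-z_*\|\Big].
\end{aligned}
$$
The last bracket is at least $-\ell^2/(2\kappa)$. Let $\eta\to0$. ∎

*Proof of Theorem 1.1, Parts 2 and 3.* Part 2 is the case $f=0$ of Proposition 3.1.

For Part 3, we may assume that $f$ is bounded. Fix $\eta>0$, let $f_\eta$ be as in (T5), and set $s=\kappa\eta/2$. Then $\psi+sf_\eta$ is $\kappa/2$-convex-concave. If the minimising player keeps the strategy given by $z_X$, strong concavity in $y$ yields
$$
V(\psi+sf_\eta)\le V(\psi)+sf_\eta(z_X)+\frac{s^2}{2\kappa}.
$$
Take expectations, and apply Proposition 3.1 to both values. This gives
$$
s\big(Ef_\eta(z_*)-Ef_\eta(z_X)\big)\le\frac{s^2}\kappa+\frac{5\Delta}{\kappa^2}.
$$
Hence $Ef(z_*)-Ef(z_X)\le\frac52\eta+10\Delta/(\kappa^3\eta)$. Optimise over $\eta$, and apply the same bound to $-f$. ∎

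### 3.4 Proof of Theorem 1.2

Assume first that $\phi$ and $\chi$ are $\kappa$-strongly convex. Take a solution of the Dyson system, and let $\nu_*$ be the law of $y_*$. By (1.1), the $x$-component of $\zeta_*$ has law $\mathcal N(0,\Gamma(Q_{\nu_*}))$.

Let $\mu$ be any probability measure on $\mathcal X$. On an extension of the probability space, choose $x\sim\mu$ such that
$$
E\langle(\zeta_*)_x,x\rangle=-\mathcal W(\Gamma(Q_{\nu_*}),\mu).
$$
Put $\hat z=(x,y_*)$. Using $\zeta_*$ and independent noise, construct $\zeta$ satisfying (3.1). Then $\zeta_x=(\zeta_*)_x$ and $\zeta_y\sim\mathcal N(0,\Sigma(Q_\mu))$. By the definition of $\mathcal W$ and Lemma 3.1,
$$
\mathcal F(\mu,\nu_*)\ge E[\psi(\hat z)+\langle\zeta,\hat z\rangle]\ge V_* .
$$
Thus $\sup_\nu\inf_\mu\mathcal F\ge V_*$. By symmetry, $\inf_\mu\sup_\nu\mathcal F\le V_*$. So both quantities equal $V_*$.

In the general case, add $\frac\kappa2(\|x\|^2-\|y\|^2)$ to $\psi$. This changes both $V$ and $\mathcal F$ by at most $\kappa r^2/2$. Letting $\kappa\to0$ proves the minimax identity. Moreover, Theorem 1.1 gives $|EV-\mathcal V|\le\kappa r^2+\Delta/\kappa^2$ for every $\kappa>0$. The choice $\kappa^3=\Delta/r^2$ (or $\kappa\to0$, if $\Delta=0$) proves (1.3). ∎

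## 4 Phase transitions for convex cones

Theorem 1.2 does not decide directly whether $\ker X$ meets $C$. The unit sphere is not convex, and an estimate with an additive error cannot detect a single ray. We overcome both problems by adding to $X$ a small independent copy of itself.

### 4.1 A statement for two cones

Let $C\subset\mathbb R^n$ and $D\subset\mathbb R^m$ be closed convex cones. Call a probability measure *non-trivial* if it is not the point mass at the origin. We say that *$D$ dominates $C$ with margin $\varepsilon$* if, for every non-trivial $\mu$ on $C$, there is a non-trivial $\nu$ on $D$ such that
$$
\mathcal W(\Gamma(Q_\nu),\mu)\le(1-\varepsilon)\,\mathcal W(\Sigma(Q_\mu),\nu).\tag{4.1}
$$
This inequality is unchanged by dilations of $\mu$ or $\nu$. In this section, constants denoted by $c$ or $c_i$ are positive and depend only on $L$.

**Theorem 4.1.** *Let $X$ be $L$-flat and let $\delta_D\ge d/L$. Suppose that $D$ dominates $C$ with margin $\varepsilon$, where $c_0d^{-1/48}\le\varepsilon\le1/2$ and $c_0$ is large enough. Then, with probability at least $1-4\exp(-c\varepsilon^{16}d)$,*
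$$
\|\Pi_D(Xx)\|\ge c\varepsilon^8\sqrt d\,\|x\|\qquad\text{for all }x\in C .
$$

We first derive a convex estimate from Theorem 1.2. Set
$$
b=\frac1{2L^{3/2}},\qquad T=\frac{4\sqrt L}{\varepsilon b},\qquad a=\frac{\varepsilon b}{4T}.
$$
Thus $a$ is a constant multiple of $\varepsilon^2$. Taking $c_0$ large, we may assume that $\sqrt d\ge T$.

**Lemma 4.1.** *Under the assumptions of Theorem 4.1, let $g\in\mathbb R^m$ and $h\in\mathbb R^n$ be standard Gaussian vectors, with $X,g,h$ independent. Then, for every $\theta\in[0,1]$,*
$$
E\min_{x\in C\cap\mathbb B}\big\{\|\Pi_D(Xx+\theta g)\|+a\langle h,x\rangle\big\}\ge a\theta\sqrt d-c_1d^{1/3}.
$$

*Proof.* Apply Theorem 1.2 with $\psi=0$ to the matrix
$$
\begin{pmatrix}X&\theta g\\ah^T&0\end{pmatrix}
$$
and the sets $(C\cap\mathbb B)\times\{1\}$ and $(D\cap\mathbb B)\times\{1\}$. For this matrix, $v^2\le L$, $\sigma^2\le L(d+2)$ and $r\le2$. So the error in (1.3) is at most $c_1d^{1/3}$.

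Constant coordinates do not contribute to $\mathcal W$. It therefore suffices to find, for each $\mu$ on $C\cap\mathbb B$, a measure $\nu'$ on $D\cap\mathbb B$ such that
$$
\mathcal W(\Sigma(Q_\mu)+\theta^2I,\nu')-\mathcal W(\Gamma(Q_{\nu'})+a^2I,\mu)\ge a\theta\sqrt d .\tag{4.2}
$$
Put $s^2=\operatorname{tr}Q_\mu$ and $t^2=s^2+\theta^2$.

We claim that there is a measure $\nu$ on $D$ that satisfies (4.1), together with
$$
\operatorname{tr}Q_\nu=1,\qquad\mathcal W(I,\nu)\ge b\sqrt d .
$$
Suppose first that $\mathcal W(I,\mu)\le s\sqrt{\delta_D}/(2\sqrt L)$. Let $\nu$ be the law of $\Pi_D(g)/\sqrt{\delta_D}$. Then $\mathcal W(I,\nu)=\sqrt{\delta_D}$ by (W3). By (1.4) and (W1),
$$
\mathcal W(\Gamma(Q_\nu),\mu)\le s\sqrt{\delta_D}/2\le\tfrac12\mathcal W(\Sigma(Q_\mu),\nu).
$$
In the opposite case, let $\nu$ be given by the domination hypothesis, normalised so that $\operatorname{tr}Q_\nu=1$. Then
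$$
s\sqrt L\,\mathcal W(I,\nu)\ge\mathcal W(\Sigma(Q_\mu),\nu)\ge\mathcal W(\Gamma(Q_\nu),\mu)\ge\mathcal W(I,\mu)>\frac{s\sqrt{\delta_D}}{2\sqrt L}.
$$
Since $\delta_D\ge d/L$, the claim holds in both cases.

Let $\xi\sim\mathcal N(0,\Sigma(Q_\mu)+\theta^2I)$ and $y\sim\nu$ be optimally coupled. The covariance of $\xi$ lies between $t^2I$ and $Lt^2I$. By (W1) and (4.1),
$$
E\langle\xi,y\rangle\ge(1-\varepsilon)\mathcal W(\Sigma(Q_\mu),\nu)+\varepsilon t\,\mathcal W(I,\nu)\ge\mathcal W(\Gamma(Q_\nu),\mu)+\varepsilon bt\sqrt d .
$$
We now truncate $y$. Since $E\|y\|^2=1$, (T1) gives
$$
E\big[\|\xi\|\|y\|\mathbf 1_{\{\|y\|>T\}}\big]\le\frac{E\|\xi\|}T+\sqrt{\operatorname{Var}\|\xi\|}\le t\sqrt L\Big(\frac{\sqrt d}T+1\Big)\le\frac{\varepsilon bt\sqrt d}2 .
$$
Let $\nu'$ be the law of $T^{-1}y\mathbf 1_{\{\|y\|\le T\}}$. It is carried by $D\cap\mathbb B$, and $Q_{\nu'}\preceq T^{-2}Q_\nu$. By the last two displays,
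$$
\mathcal W(\Sigma(Q_\mu)+\theta^2I,\nu')\ge T^{-1}\mathcal W(\Gamma(Q_\nu),\mu)+2at\sqrt d .
$$
By (W1) and (W2),
$$
\mathcal W(\Gamma(Q_{\nu'})+a^2I,\mu)\le T^{-1}\mathcal W(\Gamma(Q_\nu),\mu)+as\sqrt d .
$$
Since $2t-s\ge\theta$, this proves (4.2). ∎

*Proof of Theorem 4.1.* Let $\theta=c_2a^3$, where the small constant $c_2$ is fixed in Step 2. Then $a\theta$ is a constant multiple of $\varepsilon^8$. For $c_0$ large enough, we have $c_1d^{1/3}\le a\theta\sqrt d/4$.

*Step 1: two properties of $X$.* Define
$$
\Psi(u)=\min_{x\in C\cap\mathbb B}\|\Pi_D(Xx+\theta u)\|,\qquad U=E_h\max_{x\in C\cap\mathbb B}\big\{a\langle h,x\rangle-\|\Pi_D(Xx)\|\big\}.
$$
Lemma 4.1 and Jensen's inequality in $h$ give $E\Psi(g)\ge\frac34a\theta\sqrt d$. The same lemma, with $0$ in place of $\theta$, gives $EU\le\frac14a\theta\sqrt d$.

Both $E_g\Psi(g)$ and $U$ are 1-Lipschitz functions of $X$ for the Hilbert-Schmidt norm. By (T1), with probability at least $1-2\exp(-a^2\theta^2d/(32L))$,
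$$
E_g\Psi(g)\ge\tfrac12a\theta\sqrt d,\qquad U\le\tfrac12a\theta\sqrt d .\tag{4.3}
$$
We condition on a matrix $X$ that satisfies (4.3).

*Step 2: the almost null directions have small entropy.* Let $\lambda=3\sqrt{Ld}$ and
$$
\mathcal E=\{x\in C:\ \|x\|=1,\ \|\Pi_D(Xx)\|\le2\theta\lambda\}.
$$
By (4.3),
$$
E_h\sup_{x\in\mathcal E}\langle h,x\rangle\le\frac{U+2\theta\lambda}a\le\frac{3\theta\lambda}a .
$$
Put $\varrho=a\sqrt d/(8\lambda)$. By Sudakov's inequality (T4), $\mathcal E$ contains a $\varrho$-net $\mathcal E_0$ with
$$
\log|\mathcal E_0|\le c_3\theta^2d/a^4=c_3c_2^2a^2d .
$$
We choose $c_2\le1$ so that $c_3c_2^2\le1/(64L)$.

*Step 3: adding an independent copy.* Let $X'$ be an independent copy of the random matrix $X$. By (T1)–(T3), $\|X'\|\le\lambda$ with probability at least $1-e^{-d/2}$.

For $x_0\in\mathcal E_0$, the vector $X'x_0$ has covariance between $I$ and $LI$. The function $\Psi$ is convex and $\theta$-Lipschitz. By (T2) and (4.3), the conditional mean of $\Psi(X'x_0)$ is at least $\frac12a\theta\sqrt d$. By (T1),
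$$
P\Big(\Psi(X'x_0)<\tfrac14a\theta\sqrt d\ \Big|\ X\Big)\le\exp\Big(-\frac{a^2d}{32L}\Big).
$$
So, outside an event of probability $\exp(-a^2d/(64L))$, we have $\Psi(X'x_0)\ge\frac14a\theta\sqrt d$ for all $x_0\in\mathcal E_0$.

Suppose that this holds and that $\|X'\|\le\lambda$. For $x\in\mathcal E$,
$$
\|\Pi_D(Xx+\theta X'x)\|\ge\Psi(X'x)\ge\tfrac14a\theta\sqrt d-\theta\lambda\varrho=\tfrac18a\theta\sqrt d .
$$
For a unit vector $x\in C\setminus\mathcal E$, the left-hand side is at least $2\theta\lambda-\theta\lambda$, which is larger still. Finally, $(X+\theta X')/\sqrt{1+\theta^2}$ has the same law as $X$. This proves the theorem. ∎

### 4.2 Proof of Theorem 1.3

We use two identities. First, optimise over dilations of $\mu$, and then pointwise in $\zeta$. This gives
$$
\delta(C;Q,B)=\sup_\mu\big\{2\mathcal W(\Gamma(Q),\mu)-\langle Q_\mu,\Gamma(B)\rangle\big\}=\sup_\mu\frac{\mathcal W(\Gamma(Q),\mu)^2}{\operatorname{tr}(\Sigma(Q_\mu)B)},\tag{4.4}
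$$
where $\mu$ runs over the non-trivial measures on $C$. (The case $C=\{0\}$ of the theorem is trivial.)

Second, for $\Sigma\succ0$ and $Q\succeq0$,
$$
\mathcal W(\Sigma,\mathcal N(0,Q))^2=\inf_{B\succ0}\operatorname{tr}(\Sigma B)\operatorname{tr}(QB^{-1}).\tag{4.5}
$$
One inequality is (W2). For the other, let $\eta>0$ and choose $B\succ0$ with $B\Sigma B=Q+\eta I$. If $\xi\sim\mathcal N(0,\Sigma)$, then $B\xi\sim\mathcal N(0,Q+\eta I)$, and
$$
E\langle\xi,B\xi\rangle=\operatorname{tr}(\Sigma B)=\operatorname{tr}((Q+\eta I)B^{-1})\ge\operatorname{tr}(QB^{-1}).
$$
Letting $\eta\to0$ proves (4.5).

Combining (4.4) and (4.5), we obtain
$$
\frac{\delta_X(C)}m=\inf_{Q}\ \sup_\mu\ \frac{\mathcal W(\Gamma(Q),\mu)^2}{\mathcal W(\Sigma(Q_\mu),\mathcal N(0,Q))^2}.\tag{4.6}
$$

*(Part 1.)* Choose $Q$ for which the supremum in (4.6) is at most $1-\varepsilon/2$. The measure $\nu=\mathcal N(0,Q)$ shows that $\mathbb R^m$ dominates $C$ with margin $\varepsilon/4$. Apply Theorem 4.1 with $D=\mathbb R^m$.

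*(Part 2.)* Let $\nu$ be any non-trivial measure on $\mathbb R^m$. By (W2) and (4.5), $\mathcal W(\Sigma,\nu)\le\mathcal W(\Sigma,\mathcal N(0,Q_\nu))$ for every $\Sigma\succ0$. So (4.6) provides a non-trivial $\mu$ on $C$ with
$$
\mathcal W(\Sigma(Q_\mu),\nu)\le(1+\varepsilon/2)^{-1/2}\,\mathcal W(\Gamma(Q_\nu),\mu).
$$
Hence, for the $L$-flat matrix $X^T$, the cone $C$ dominates $\mathbb R^m$ with margin $\varepsilon/8$.

Taking $\nu=\mathcal N(0,I_m/m)$, and using (1.4) and (W3), we also get $\sqrt m\le\sqrt{L\delta_C}$. Thus $\delta_C\ge d/L^2$. We may therefore apply Theorem 4.1 to $X^T$, with $L^2$ in place of $L$.

It follows that, with the required probability, $\Pi_C(X^Ty)\ne0$ for every $y\ne0$. This means that the convex cone $XC$ has a trivial polar cone. Hence $XC=\mathbb R^m$. ∎

## 5 Appendix

### 5.1 Standard tools

For (T1)–(T4), see [9, 21].

- **(T1)** Let $g$ be standard Gaussian and let $F$ be $\ell$-Lipschitz. Then $\operatorname{Var}F(g)\le E\|\nabla F(g)\|^2$. Moreover, each of $P(F(g)-EF(g)\ge t)$ and $P(F(g)-EF(g)\le-t)$ is at most $e^{-t^2/(2\ell^2)}$.
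- **(T2)** If $\xi$ and $\xi'$ are centred Gaussian with $\operatorname{Cov}\xi\preceq\operatorname{Cov}\xi'$, then $EF(\xi)\le EF(\xi')$ for every convex $F$. This is Jensen's inequality.
- **(T3)** An $m\times n$ matrix $G$ with independent standard Gaussian entries satisfies $E\|G\|\le\sqrt m+\sqrt n$.
- **(T4)** A bounded set $\mathcal E\subset\mathbb R^n$ contains a $\varrho$-net whose cardinality has logarithm at most $c\,\varrho^{-2}(E\sup_{x\in\mathcal E}\langle g,x\rangle)^2$, where $c$ is an absolute constant.
- **(T5)** (Lasry and Lions [15].) Let $f$ be bounded and 1-Lipschitz on $\mathbb R^d$, and let $\eta>0$. There is a differentiable 1-Lipschitz function $f_\eta$ with $|f-f_\eta|\le\eta$ whose gradient is $1/\eta$-Lipschitz.

### 5.2 Optimality of the condition in Theorem 1.2

Let $h,g_1,\dots,g_k$ be independent standard Gaussian vectors in $\mathbb R^k$. Take $n=k$ and $m=k^2+1$, and define $X$ by
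$$
Xx=(\langle h,x\rangle,\ x_1g_1,\dots,x_kg_k).
$$
Let $\psi=0$, $\mathcal X=[-k^{-1/2},k^{-1/2}]^k$ and $\mathcal Y=\{1\}\times(k^{-1/2}\mathbb B)^k$. Then $v=1$, $\sigma^2=k+1$, $d=k^2+k+1$ and $r^2=3$. In particular, $\sqrt d\,v^2/\sigma^2\to1$ as $k\to\infty$.

Direct optimisation gives
$$
V=-\frac1{\sqrt k}\sum_{j=1}^k\Big(|h_j|-\frac{\|g_j\|}{\sqrt k}\Big)_+ .
$$
Hence $EV/\sigma\to-E(|N|-1)_+<0$, where $N\sim\mathcal N(0,1)$.

On the other hand, let $\nu$ be the law of $\big(1,(k^{-1/2}g_j/\|g_j\|)_{j\le k}\big)$, so that $\Gamma(Q_\nu)=(1+1/k)I$. For any $\mu$ on $\mathcal X$, put $s_j^2=\int x_j^2d\mu$. Since $E\|g_j\|\ge\sqrt{k-1}$, we have
$$
\mathcal W(\Sigma(Q_\mu),\nu)\ge\Big(1-\frac1k\Big)\sum_js_j,\qquad\mathcal W(\Gamma(Q_\nu),\mu)\le\Big(1+\frac1k\Big)\sum_js_j .
$$
Since $\sum_js_j\le\sqrt k$, it follows that $\mathcal V\ge-2/\sqrt k$.

Thus $\mathcal V-EV$ is of order $\sigma r^2$, and (1.3) is attained up to a constant. The approximation fails because the conditional covariance of the field $Xx$ no longer concentrates. This is the quantity controlled in Step 3 of Proposition 2.1.

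## References

[1] O. Ajanki, L. Erdős and T. Krüger. Stability of the matrix Dyson equation and random matrices with correlations. *Probab. Theory Related Fields* 173, 2019.

[2] D. Akhtiamov, D. Bosch, R. Ghane, K. N. Varma and B. Hassibi. A novel Gaussian min-max theorem and its applications. Preprint, 2024.

[3] D. Amelunxen, M. Lotz, M. B. McCoy and J. A. Tropp. Living on the edge: phase transitions in convex programs with random data. *Inf. Inference* 3, 2014.

[4] A. S. Bandeira, M. T. Boedihardjo and R. van Handel. Matrix concentration inequalities and free probability. *Invent. Math.* 234, 2023.

[5] Z. Bao, Q. Han and X. Xu. A leave-one-out approach to approximate message passing. *Ann. Appl. Probab.*, 2025.

[6] J. Barbier and N. Macris. The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference. *Probab. Theory Related Fields* 174, 2019.

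[8] D. Bosch and A. Panahi. A novel convex Gaussian min max theorem for repeated features. *AISTATS*, 2025.

[9] S. Boucheron, G. Lugosi and P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.

[10] X. Fernique. Évaluations de processus gaussiens composés. In *Probability in Banach Spaces*, Lecture Notes in Math. 526, 1976.

[11] L. Goldstein, I. Nourdin and G. Peccati. Gaussian phase transitions and conic intrinsic volumes: Steining the Steiner formula. *Ann. Appl. Probab.* 27, 2017.

[12] Y. Gordon. Some inequalities for Gaussian processes and applications. *Israel J. Math.* 50, 1985.

[14] Z. Kabluchko. Central limit theorems for conic intrinsic volumes and Wiener chaos analysis of convex cones. arXiv:2611.39126, 2026.

[15] J.-M. Lasry and P.-L. Lions. A remark on regularization in Hilbert spaces. *Israel J. Math.* 55, 1986.

[16] M. E. Mallory, K. H. Huang and M. Austern. Universality of high-dimensional logistic regression and a novel CGMT under dependence with applications to data augmentation. *COLT*, 2025.

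[17] S. Oymak and J. A. Tropp. Universality laws for randomized dimension reduction, with applications. *Inf. Inference* 7, 2018.

[18] R. T. Rockafellar. *Convex Analysis*. Princeton University Press, 1970.

[19] M. Stojnic. A framework to characterize performance of LASSO algorithms. arXiv:1303.7291, 2013.

[20] C. Thrampoulidis, S. Oymak and B. Hassibi. Regularized linear regression: a precise analysis of the estimation error. *COLT*, 2015.

[21] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
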